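# Smashing localizations and the Berkovich spectrum

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the smashing subcategories of $D(R)$ by valuations of rank at most one, for every commutative ring $R$ satisfying a Briançon–Skoda type bound. The class includes noetherian local rings, stably coherent rings of finite weak dimension, and perfect $\mathbb F_p$-algebras of finite valuative dimension. For the last of these, smashing subcategories correspond to scale-invariant open subsets of the Berkovich spectrum, and Bousfield classes to arbitrary scale-invariant subsets. For a finite-dimensional perfectoid algebra, the smashing ideals of the almost derived category are the open subsets of its Berkovich space. We also obtain a classification for all finitely presented algebras over valuation rings.

## 1. Introduction

All rings are commutative. Let $\operatorname{Sm}(R)$ be the lattice of smashing subcategories of $D(R)$. The telescope conjecture for $R$ says that each of them is generated by perfect complexes.

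Krause [K] set out to understand the smashing localizations for which this fails. He identified $\operatorname{Sm}(R)$ with the lattice of idempotent, saturated, shift-invariant ideals of maps between perfect complexes, and related it to almost ring theory. His correspondence leaves open the problem of finding these ideals.

### Previous results

* For noetherian $R$ the telescope conjecture holds, and $\operatorname{Sm}(R)$ is the lattice of specialization closed subsets of $\operatorname{Spec}R$ (Neeman [N]). Hrbek [H] treats further cases in which the conjecture holds. In those cases the answer is Thomason's classification [T].
* Keller [Ke] gave a counterexample. Bazzoni and Šťovíček [BŠ] computed $\operatorname{Sm}(R)$ for valuation domains and decided the conjecture in weak global dimension at most one. See also [BT, ŠT].
* Every idempotent ideal of $R$ gives a smashing subcategory [HS, BH]. Barthel and Heard [BH] used this to show that, for general $R$, the lattice $\operatorname{Sm}(R)$ is not the lattice of open sets of any space.

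To my knowledge, the only rings violating the telescope conjecture for which $\operatorname{Sm}(R)$ had been computed are valuation domains and their close relatives. We give a classification that applies in arbitrary finite weak dimension. By [BH], a classification by a space needs some hypothesis on $R$. Ours is the following.

**Definition.** The *valuative index* $\nu(R)$ is the least $N\ge1$ with this property: if $Q$ is a perfect complex and $x\colon R\to Q$ vanishes after base change to every valuation ring over $R$, then $x^{\otimes N}=0$. If there is no such $N$, put $\nu(R)=\infty$.

Taking $Q$ to be a Koszul complex shows that $f^{\nu(R)}\in J$ whenever $f$ is integral over a finitely generated ideal $J$. So $\nu(R)<\infty$ is a derived form of a uniform Briançon–Skoda bound; compare [MMRS].

### The classifying space

Let $M(R)$ be the Berkovich spectrum of $R$ with the trivial norm. Its points $v$ are the multiplicative non-archimedean seminorms $|\cdot|_v\colon R\to[0,1]$, and it has the topology of pointwise convergence. The group $\mathbb R_{>0}$ acts by taking powers.

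Each $v$ determines a valuation ring $V_v$ of rank at most one in the residue field of its kernel. Its *centre* is the prime $c(v)=\{f:|f|_v<1\}$. For $\mathcal S\in\operatorname{Sm}(R)$ put
$$\operatorname{supp}\mathcal S=\{v\in M(R): V_v\notin\mathcal S^\perp\}.$$

A *test ring* is the valuation ring $O$ of a real-valued field with dense value group. A *test point* is a homomorphism $R\to O$ to a test ring. It lies over a point $v\in M(R)$ and factors through a faithfully flat map $V_v\to O$. Every valuation ring of rank at most one embeds isometrically in a test ring.

**Definition.** A subset $U\subseteq M(R)$ is *almost open* if the following holds. For every test point $R\to O$ over $U$ and all $a\in\mathfrak m_O$ and $0\ne b\in O$, there is a finite linear system $Dy=x$ over $R$ such that

1. the system is solvable in $V_w$ for every $w\notin U$;
2. some row vector $\lambda$ over $O$ satisfies $\lambda D\equiv0$ and $\lambda x\equiv a \pmod b$.

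The almost open sets form a topology (Lemma 4.1).

### Results

**Theorem A.** *If $\nu(R)<\infty$, then $\operatorname{supp}$ is an isomorphism from $\operatorname{Sm}(R)$ onto the lattice of almost open subsets of $M(R)$.*

In particular $\operatorname{Sm}(R)$ is then spatial. Moreover, the telescope conjecture holds exactly when every almost open set is $c^{-1}(Z)$ for a Thomason subset $Z$.

A ring is *stably coherent* if all polynomial rings over it in finitely many variables are coherent. A *perfect ring* is an $\mathbb F_p$-algebra with bijective Frobenius. The *valuative dimension* of $R$ is the supremum of the ranks of the valuation rings $R/\mathfrak p\subseteq W\subseteq k(\mathfrak p)$.

**Theorem B.** *The valuative index is finite for:*

1. *rings of weak global dimension at most one;*
2. *stably coherent rings of weak global dimension $\le d$, with $\nu\le d+1$;*
3. *perfect rings of weak global dimension or valuative dimension $\le d$, with $\nu\le d+1$;*
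4. *finite-dimensional quasi-excellent rings, and all noetherian local rings;*
5. *smooth algebras over rings of finite index, and filtered colimits of rings of bounded index.*

The next three theorems make the answer explicit in cases where the telescope conjecture fails.

**Theorem C.** *Let $R$ be a perfect ring.*

1. *If $R$ has finite weak global dimension or finite valuative dimension, then $\operatorname{Sm}(R)$ is the lattice of open subsets of the quotient space $M(R)/\mathbb R_{>0}$.*
2. *If $R$ has finite valuative dimension, then the Bousfield lattice of $D(R)$ is the lattice of all subsets of $M(R)/\mathbb R_{>0}$.*

This applies to the perfection of any finite-dimensional noetherian $\mathbb F_p$-algebra.

For example, let $R=\mathbb F_p[x,y]_{\rm perf}$. The valuations that are monomial in $x,y$, with $|x|=\frac12$ and $0<|y|<1$, form an interval. Restricting supports maps $\operatorname{Sm}(R)$ onto the Euclidean topology of that interval. All these valuations have the same kernel and centre. So the smashing subcategory with support $\{|y|<|x|\}$ cannot be built, by joins and finite meets, from finite localizations and idempotent ideals of $R$.

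**Theorem D.** *Let $K$ be a perfectoid field, $\varpi\in K^\circ$ a pseudo-uniformizer dividing $p$, and $t\in K^{\flat\circ}$ an element with $|t|=|\varpi|$. Let $\mathcal A$ be a perfectoid $K$-algebra with tilt $\widehat R[1/t]$, where $R$ is a $t$-torsion-free perfect $K^{\flat\circ}$-algebra as in Theorem C(1). Then the smashing tensor ideals of the almost derived category $D(\mathcal A^\circ/\varpi)^a$ correspond to the open subsets of the Berkovich spectrum of $\mathcal A$.*

An example is $\mathcal A=K\langle T_1^{1/p^\infty},\dots,T_n^{1/p^\infty}\rangle$.

Proposition 7.1 extends Theorem A to all finitely presented algebras over Prüfer domains. Over a ring such as $\mathcal O_{\mathbb C_p}$ the answer is as follows.

**Theorem E.** *Let $(V,\mathfrak m)$ be the valuation ring of an algebraically closed field with a nontrivial non-archimedean absolute value, and let $S$ be a finitely presented $V$-algebra. Then $\operatorname{Sm}(S)$ is the lattice of pairs $Z'\subseteq Z$ of specialization closed subsets of $\operatorname{Spec}S$ with $Z'$ contained in the special fibre. The subcategory attached to $(Z',Z)$ is generated by the perfect complexes supported on $Z'$ and the complexes $\mathfrak m\otimes_VC$ with $C$ perfect and supported on $Z$.*

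### Method

An $R$-algebra defines an increasing sequence of subcategories $\mathcal Z_n$ of $D(R)$, indexed by a nilpotence exponent. Under a condition at the test points, we show that the sequence stops at $n=2$ over every valuation ring, and hence at $n=2\nu(R)$ over $R$. The stable value is triangulated, and is the class of local objects of a smashing localization.

The nilpotence formalism follows Mathew [M] and Bhatt–Scholze [BS]. The use of intervals of primes in a valuation ring is inspired by [BŠ] and [BM]. Clausen and Scholze [CS] relate idempotent algebras in analytic module categories to Berkovich spectra; here the category is the ordinary derived category.

## 2. Preliminaries

Grading is cohomological. Unless otherwise indicated, $\otimes$ is the derived tensor product over $R$. An *algebra* is a commutative algebra in the derived $\infty$-category. Fields count as valuation rings.

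A smashing subcategory $\mathcal S$ corresponds to a triangle $\Gamma\to R\to A$ with $\Gamma\otimes A=0$ [BF]. Here $A$ is an algebra and $\mathcal S=\{X:A\otimes X=0\}$. The *local* objects, those of $\mathcal S^\perp$, are the $X$ with $\Gamma\otimes X=0$. They are closed under products and coproducts. We use the following converse ([RS, Theorem 7.7]; see [BH, §3.1]).

**(F)** A full triangulated subcategory of $D(R)$ closed under products and coproducts is the class of local objects of a unique smashing subcategory.

A map $f$ is *phantom* if $H^*(f\otimes C)=0$ for all perfect $C$. It is *pure* if $H^*(f\otimes C)$ is injective for all perfect $C$. By passing to filtered colimits, either condition then holds for all $C\in D(R)$. So phantoms are stable under tensoring, base change and restriction of scalars. A phantom with source $R$ is zero. Put
$$\mathcal Z(f)=\{X\in D(R):f\otimes X\text{ is phantom}\}.$$
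This class is closed under shifts, coproducts, pure subobjects, and tensoring with arbitrary objects.

**Lemma 2.1.** *If $X'\to X\to X''$ is a triangle with $X'\in\mathcal Z(f)$ and $X''\in\mathcal Z(g)$, then $X\in\mathcal Z(f\otimes g)$.*

*Proof.* Take a cohomology class with coefficients in $X\otimes C$ and apply $g$. The result vanishes with coefficients in $X''\otimes C$. So it comes from $X'\otimes C$, and is killed by $f$. ∎

For an algebra $S$, let $\iota_S\colon I_S\to R$ be the fibre of the unit, and put $\mathcal Z_n(S)=\mathcal Z(\iota_S^{\otimes n})$ for $n\geq 1$. These classes increase with $n$, and $\mathcal Z_1(S)$ contains all $S$-modules.

For $Q$ perfect, say that $S$ *kills* $x\colon R\to Q$ if $x$ vanishes in $H^0(Q\otimes S)$. Then
$$\mathcal Z_n(S)=\bigcap_{S\text{ kills }x}\mathcal Z(x^{\otimes n}).\tag{2.1}$$
Indeed, $S$ kills $x$ exactly when the dual map $x^\vee$ factors through $\iota_S$. A map of perfect complexes and its dual generate the same tensor ideal of maps. Finally, $I_S$ is a filtered colimit of perfect complexes $P_i$, and $I_S^{\otimes n}=\operatorname{colim}P_i^{\otimes n}$.

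By (2.1), $\mathcal Z_n(S)$ is closed under products.

For a smashing triangle $\Gamma\to R\to A$,
$$\mathcal Z_n(A)\text{ is the class of local objects, for every }n.\tag{2.2}$$
Indeed, $\Gamma^{\otimes n}\simeq\Gamma$. If $\Gamma\otimes X\to X$ is phantom, tensoring it with $\Gamma$ gives a phantom isomorphism, so $\Gamma\otimes X=0$.

**Lemma 2.2.** *If $R\in\mathcal Z_N(S)$ and $X\otimes S\in\mathcal Z(f)$, then $X\in\mathcal Z(f^{\otimes N})$.*

*Proof.* The map $X\to X\otimes\operatorname{cone}(\iota_S^{\otimes N})$ is pure. Its target has a filtration with the $N$ quotients $X\otimes S\otimes I_S^{\otimes i}$, $0\le i<N$. Apply Lemma 2.1. ∎

Let $P$ be the product of all valuation rings $R/\mathfrak p\subseteq W\subseteq k(\mathfrak p)$, over all primes $\mathfrak p$. Every map from $R$ to a valuation ring factors through one of these. Hence (2.1) gives
$$\nu(R)\le N\iff R\in\mathcal Z_N(P).\tag{2.3}$$
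Finitely generated ideals of $P$ are principal and projective, so the local rings of $P$ are valuation rings.

## 3. The stabilization theorem

Let $W$ be a valuation ring over $R$. For an algebra $S$ put
$$\Sigma_W(S)=\{(a,b)\in W^2: a\cdot1\in b\,H^0(S\otimes W)\}.$$
Equivalently, $a$ vanishes in $H^0(S\otimes W/bW)$. We allow $b=0$.

**Lemma 3.1.** *An object $X\in D(W)$ lies in the class $\mathcal Z_n(S\otimes W)$, formed in $D(W)$, if and only if*
$$a^nH\subseteq bH$$
*for all $(a,b)\in\Sigma_W(S)$ and all $H=H^0(X\otimes_WC)$ with $C$ perfect over $W$.*

*Proof.* Write $[a,b]\colon W\to W/bW$ for the map given by $a$. The kernel of $H^0(Y)\to H^0(Y\otimes_WW/bW)$ is $bH^0(Y)$. So the condition says that $[a^n,b]\otimes X$ is phantom. It is necessary by (2.1), since $[a^n,b]$ factors through $[a,b]^{\otimes n}$.

Conversely, a perfect complex over $W$ is a finite sum of shifts of modules $W/bW$. So a map $x$ killed by $S\otimes W$ has components $[a_i,b_i]$ with $(a_i,b_i)\in\Sigma_W(S)$. The components of $x^{\otimes n}$ are $n$-fold tensor products of these. In such a product, choose a factor $[a_j,b_j]$ for which $a_j$ divides the other $a_i$ that occur. The product then factors through $[a_j^n,b_j]$. Now use (2.1). ∎

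Given a test point $R\to O$, we say that

* $S$ is *null at $O$* if $\Sigma_O(S)$ contains every $(a,b)$ with $a\in\mathfrak m_O$ and $b\neq0$;
* $S$ is *split at $O$* if $O\to S\otimes O$ has a retraction in $D(O)$.

If $S$ is split at $O$, then $a\in bO$ for every $(a,b)\in\Sigma_O(S)$. Nullity passes to finite products and to $S$-algebras.

**Lemma 3.2.** *Let $\Gamma\to R\to A$ be a smashing triangle with support $U$. Then $A$ is null at the test points over $U$ and split at all the others.*

*Proof.* Outside $U$ we have $A\otimes O=O$. Over $U$, faithful flatness gives $\Gamma\otimes O\ne0$. By (2.2) and Lemma 3.1, there is then a pair $(a_0,b_0)\in\Sigma_O(A)$ with $|b_0|<|a_0|$.

Choose $e\neq0$ with $|b_0|\le|e|<|a_0|$. By Lemma 3.1, $O/eO\notin\mathcal Z_1(A\otimes O)$. By (2.2), it lies in no $\mathcal Z_n(A\otimes O)$. So for each $n$ there is $(a,b)\in\Sigma_O(A)$ with $a^n\notin eO$ and $a^n\notin bO$.

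Thus $|a|>|e|^{1/n}$, and $b=au$ with $|u|<1$. In the ring $E=H^0(A\otimes O)$ we have $a\in auE$, hence $a\in u^kE$ for all $k$. Therefore $a\in b'E$ for every $b'\ne0$. Since $|e|^{1/n}\to1$, every element of $\mathfrak m_O$ is a multiple of such an $a$. ∎

The following is the main step.

**Theorem 3.3.** *Let $\nu(R)=N<\infty$, and let $S,T$ be algebras. Suppose that at every test point either $S$ is null or $T$ is split. Then*
$$\mathcal Z_m(S)\subseteq\mathcal Z_{2N}(T)\qquad\text{for all }m.$$

*Proof.* We first prove a statement about modules.

**Claim.** *Let $W$ be a valuation ring over $R$, and $H$ a $W$-module with $s^mH\subseteq eH$ for all $(s,e)\in\Sigma_W(S)$. Then $a^2H\subseteq bH$ for all $(a,b)\in\Sigma_W(T)$.*

We may assume $a^2\notin bW$, so that $a\neq0$ and $b\in a^2W$. We show that then even $aH\subseteq bH$.

*Step 1: $aH=a^2H$.* We may assume that $a$ is not a unit. Put
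$$\mathfrak q=\sqrt{aW},\qquad \mathfrak p=\bigcap_ka^kW,\qquad W'=W_{\mathfrak q}/\mathfrak pW_{\mathfrak q}.$$
Then $W'$ is a valuation ring of rank one in which $|b|\leq |a|^2$ and $0<|a|<1$. Embed it in a test ring $O$, taking $O=W'$ if its value group is dense. Since $a\notin bO$, the algebra $T$ is not split at $O$. Hence $S$ is null at $O$. Consider
$$E=H^0(S\otimes W'/a^2W')=H^0(S\otimes W/a^2W)_{\mathfrak q}.$$

There is $s_0\in W$ with $|s_0|^m>|a|$ and $s_0\cdot1=0$ in $E$. If $O=W'$, this follows directly from nullity. Otherwise $W'$ is discrete, with uniformizer $\pi$, and we can take $s_0=1$. For if $1\neq0$ in $E$, then by flatness the annihilator of $1$ in $E\otimes_{W'}O$ is contained in $\pi O$. But by nullity it contains $\mathfrak m_O$.

Multiplying $s_0$ by an element outside $\mathfrak q$, we obtain $(s,a^2)\in\Sigma_W(S)$ with $|s|^m>|a|$. Then $s^m$ divides $a$ in $W$, and so $aH\subseteq s^mH\subseteq a^2H$.

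*Step 2: $aH\subseteq bH$.* Suppose not, and put
$$\mathfrak r=\{e\in W:aH\not\subseteq eH\}.$$
This set contains $b$, omits $a$, and is closed under multiples. So it is a proper ideal of the valuation ring $W$. It is prime, because for $e,e'\notin\mathfrak r$ Step 1 gives
$$aH=a^2H\subseteq e\,aH\subseteq ee'H.$$

Embed the trivially valued field $k(\mathfrak r)$ in a test ring $O$. There $a$ is a unit and $b=0$, so $T$ is not split and $S$ is null. For $b'\in O$ we have
$$H^0(S\otimes O/b'O)=H^0(S\otimes k(\mathfrak r))\otimes_{k(\mathfrak r)}O/b'O.$$
Taking $b'$ to be a nonzero nonunit, nullity forces $1=0$ in $H^0(S\otimes k(\mathfrak r))$.

Since $k(\mathfrak r)=\operatorname{colim}_{e\in\mathfrak r}(W/eW)_{\mathfrak r}$, there is a pair $(s,e)\in\Sigma_W(S)$ with $s\notin\mathfrak r$ and $e\in\mathfrak r$. As $s^m\notin\mathfrak r$, we get $aH\subseteq s^mH\subseteq eH$. This contradicts $e\in\mathfrak r$ and proves the Claim.

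Now let $X\in\mathcal Z_m(S)$. For each valuation ring $W$ over $R$, base change gives $X\otimes W\in\mathcal Z_m(S\otimes W)$. By the Claim and Lemma 3.1, it lies in $\mathcal Z_2(T\otimes W)$, and hence, after restriction, in $\mathcal Z_2(T)$.

Vanishing of a $P$-linear map can be checked at the local rings of $P$, so $X\otimes P\in\mathcal Z_2(T)$. Lemma 2.2 and (2.3) give $X\in\mathcal Z_{2N}(T)$. ∎

## 4. The classification

For $U\subseteq M(R)$ put $B_U=\prod_{w\notin U}V_w$.

**Lemma 4.1.** *A set $U$ is almost open if and only if $B_U$ is null at every test point over $U$. The almost open sets form a topology. Each of them is Berkovich open and $\mathbb R_{>0}$-invariant.*

*Proof.* In this proof tensor products are underived. Put $L=\operatorname{coker}D$. Condition (1) of the definition says that $x$ vanishes in $L\otimes B_U$. Condition (2) gives an $R$-linear map $L\to O/bO$ sending $x$ to $a$. Together they imply that $a$ vanishes in $O/bO\otimes B_U$. For the converse, write $O/bO$ as a filtered colimit of finitely presented $R$-modules.

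If $U\subseteq U'$, then $B_{U'}$ is a $B_U$-algebra. For any $U,U'$, the ring $B_{U\cap U'}$ is an algebra over $B_U\times B_{U'}$. This gives closure under unions and finite intersections.

By Smith normal form, $Dy=x$ is solvable in a valuation ring exactly when, for each $j$, the $j\times j$ minors of $D$ and of $(D\mid x)$ generate the same ideal. So the set of $w$ for which it is unsolvable in $V_w$ is open and invariant. Taking $a\notin bO$ in the definition shows that an almost open set is a union of such sets. ∎

**Proof of Theorem A.**

*Supports are almost open.* Let $\Gamma\to R\to A$ have support $U$. The ring $B_U$ is a product of local objects, so it is an $A$-algebra. By Lemma 3.2 it is null at every test point over $U$.

*The order is preserved and reflected.* Preservation is clear. Suppose that $\operatorname{supp}\mathcal S'\subseteq\operatorname{supp}\mathcal S$, and let $A',A$ be the corresponding algebras. By Lemma 3.2, at each test point either $A$ is null or $A'$ is split. Theorem 3.3 and (2.2) give
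$$\mathcal S^\perp=\mathcal Z_1(A)\subseteq\mathcal Z_{2N}(A')=\mathcal S'^\perp,$$
where $N=\nu(R)$. Hence $\mathcal S'\subseteq\mathcal S$.

*Every almost open set $U$ occurs.* Put $B=B_U$. It is null at the test points over $U$. It is split at a test point $O$ over $w\notin U$, by means of $B\to V_w\to O$. Theorem 3.3 with $S=T=B$ gives
$$\mathcal Y:=\mathcal Z_{2N}(B)=\mathcal Z_{4N}(B).$$
By Lemma 2.1, $\mathcal Y$ is closed under extensions. It is also closed under shifts, products and coproducts. By (F), it is the class of local objects of a smashing triangle $\Gamma\to R\to A$.

If $w\notin U$, then $V_w$ is a $B$-module, so it is local.

Let $v\in U$, choose a test point $O$ over $v$, and suppose that $V_v$ is local. Then $A\otimes O=O$. Since $A\in\mathcal Z_{2N}(B)$, base change gives $O\in\mathcal Z_{2N}(B\otimes O)$. By Lemma 3.1 and nullity, $a^{2N}\in bO$ for all $a\in\mathfrak m_O$ and $b\ne0$, which is absurd. So the support is exactly $U$. ∎

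**Remark 4.2.** For noetherian $R$, the almost open sets give Neeman's answer. Let $U$ be almost open and $v\in U$. Choose a nonzero nonunit $b$ with $c(v)O\subseteq bO$, and $a\in \mathfrak m_O\setminus bO$. The resulting system is unsolvable in $k(c(v))$, so $U$ contains the trivial valuation at $c(v)$. Conversely, if $U$ contains the trivial valuation at $\mathfrak p$, it contains every point with kernel or centre $\mathfrak p$. Discrete valuations realize all specializations. Hence $U=c^{-1}(Z)$ with $Z$ specialization closed.

## 5. Rings of finite valuative index

Clearly $\nu(R)\le\sup_{\mathfrak p}\nu(R_{\mathfrak p})$. For a ring map $R\to S$, Lemma 2.2 gives
$$R\in\mathcal Z_n(S)\ \Longrightarrow\ \nu(R)\le n\,\nu(S).\tag{5.1}$$

**Lemma 5.1.** *Let $R$ have weak global dimension $\le d$, and let $x\colon R\to Q$ with $Q$ perfect. Let $C=(C^0\to C^1\to\cdots)$ be a complex of $R$-modules whose terms are $R$-algebras killing $x$. If there is a pure map $R\to C$, then $x^{\otimes(d+1)}=0$.*

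*Proof.* By Lemma 2.1, the brutal truncation $\sigma^{\le d}C$ lies in $\mathcal Z(x^{\otimes(d+1)})$. So it suffices to show that $R\to\sigma^{\le d}C$ is pure.

Let $F$ be a bounded complex of finite projective modules, and put $L=\operatorname{coker}(F^{-1}\to F^0)$. The map $F\to L$ is injective on $H^0$. The map $L\to H^0(L\otimes C)$ is injective by purity. Since $L$ has flat dimension $\le d$, we have $H^0(L\otimes\sigma^{>d}C)=0$. So $H^0(F)$ injects into $H^0(L\otimes\sigma^{\le d}C)$, and hence into $H^0(F\otimes\sigma^{\le d}C)$. ∎

**Proof of Theorem B.** Throughout, $x\colon R\to Q$ is killed by all valuation rings over $R$.

**(1)** The local rings of $R$ are valuation rings, so $\nu(R)=1$.

**(2)** We may assume that $R$ is local. It is then a domain [G, §4.2], with fraction field $F$ say. Each valuation ring $R\subseteq W\subseteq F$ contains a finitely generated $R$-subalgebra killing $x$. By quasi-compactness of the Riemann–Zariski space, finitely many such subalgebras suffice. Let $y_1,\dots,y_n\in F$ list all their generators.

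Let $Y_0\subseteq(\mathbb P^1_R)^n$ be the scheme-theoretic closure of the $F$-point $(y_1,\dots,y_n)$. A local ring of $Y_0$ is dominated by some $W$, and it contains every $y_i$ that lies in $W$. So it kills $x$. Therefore $x$ vanishes on each standard affine chart of $Y_0$.

Write $Y_0$ as a filtered intersection of finitely presented closed subschemes $Y$ of $(\mathbb P^1_R)^n$. For $Y$ small enough, $x$ vanishes on each standard chart of $Y$, and $Y_F=\operatorname{Spec}F$. Let $C$ be the Čech complex of $\mathcal O_Y$ for these charts.

The ring $R[T_1,\dots,T_n]$ is coherent of finite weak dimension, so $\mathcal O_Y$ is a perfect complex on $(\mathbb P^1_R)^n$. Hence the algebra $C\simeq R\Gamma(Y,\mathcal O_Y)$ is a perfect $R$-complex with $C\otimes F\simeq F$.

We now use a trace argument that I know as due to Bhatt. The composite
$$R\to C\to R\operatorname{Hom}(C,C)\xrightarrow{\rm tr}R$$
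is the Euler characteristic of $C$, which is $1$. So $R\to C$ splits, and Lemma 5.1 applies.

**(3)** On perfect schemes, the structure sheaf is a sheaf for the $v$-topology, with no higher cohomology on affines [BS, Theorem 4.1]. The map $R\to P$ is a $v$-cover of perfect rings. So its ordinary Amitsur complex resolves $R$. If $R$ has weak global dimension $\le d$, Lemma 5.1 applies.

Suppose instead that $R$ has valuative dimension $\le d$. The cdh topos of $\operatorname{Spec}R$ then has cohomological dimension $\le d$, and henselian valuation rings form a conservative family of its points [EHIK, §2.4].

Put $\mathcal O(Y)=\Gamma(Y_{\rm perf},\mathcal O_{Y_{\rm perf}})$. Since cdh covers are $v$-covers, $R\Gamma_{\rm cdh}(\operatorname{Spec}R,\mathcal O)=R$. The map $x\colon\mathcal O\to Q\otimes\mathcal O$ is zero on cohomology stalks, so it factors through $\tau^{\le-1}(Q\otimes\mathcal O)$. Thus $x^{\otimes(d+1)}$ factors through
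$$\tau^{\le-d-1}(Q^{\otimes(d+1)}\otimes\mathcal O).$$
This bounded complex has no hypercohomology in degree $0$.

**(4)** By Gabber's weak local uniformization [ILO, Exp. VII, Théorème 1.1], a quasi-excellent ring has a finite type $h$-cover $R\to S$ with $S$ regular. An $h$-cover of noetherian rings is descendable, meaning that $\iota_S^{\otimes n}=0$ for some $n$ [BS, Proposition 11.25]. If $R$ is finite-dimensional, so is $S$, and (2) and (5.1) apply.

For a noetherian local ring, $R\to\widehat R$ is pure and $\widehat R$ is excellent. Apply (5.1) again.

**(5)** Let $S$ be smooth over $R$, of relative dimension $\le n$. The local rings of $S\otimes P$ are localizations of smooth algebras over valuation rings. They are stably coherent [G, §7.3] and have weak global dimension $\le n+1$. By (2), (5.1) and the base change of (2.3), we get $\nu(S)\le(n+2)\nu(R)$.

Finally let $R=\operatorname{colim}R_i$, and descend $x$ to some stage. Suppose that at every later stage $j$ there is a valuation ring $W_j$ over $R_j$ that does not kill $x$. The ultraproduct of the $W_j$, along an ultrafilter containing all tails, is a valuation ring over $R$. It does not kill $x$, since killing $x$ amounts to solving a finite linear system. This is a contradiction. So $x$ is killed by all valuation rings over some $R_j$, and $\nu(R)\le\sup\nu(R_i)$. ∎

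## 6. Perfect rings

**Lemma 6.1.** *For any ring $R$, the sets $\{|g|<|f|\}$ form a subbasis for the invariant open subsets of $M(R)$.*

*Proof.* These sets are open and invariant. Let $U$ be open and invariant, and let $v\in U$. Choose $h_1,\dots,h_n\in R$ and $0<\varepsilon<1$ such that $U$ contains every $w$ with $\bigl||h_j|_w-|h_j|_v\bigr|<\varepsilon$ for all $j$.

Suppose first that $0<|t|_v<1$ for some $t$. Impose $0<|t|<1$, together with finitely many strict inequalities between powers of $|h_j|$ and of $|t|$ that hold at $v$. Choose these so that, when $|t|_w=|t|_v$, they force the estimates above. Any $w$ satisfying them can be rescaled so that $|t|_w=|t|_v$. Hence it lies in $U$.

Otherwise $v$ takes only the values $0$ and $1$. Let $f$ be the product of those $h_j$ with $|h_j|_v=1$, and choose $k$ with $(1-\varepsilon/2)^k<\varepsilon$. Impose $|f|>0$, and $|h_j|<|f|^k$ for the remaining $j$. Let $w$ satisfy these conditions. If $|f|_w<1$, rescale so that $|f|_w=1-\varepsilon/2$. If $|f|_w=1$, take a large power of $w$. In both cases the estimates hold, so $w\in U$. ∎

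**Proof of Theorem C(1).** By Theorems A and B and Lemmas 4.1 and 6.1, it suffices to show that $U=\{|g|<|f|\}$ is almost open.

Put $f_n=f^{1/p^n}$ and $g_n=g^{1/p^n}$. Outside $U$ we have $|f_n|\le|g_n|$, so $f_n\in g_nB_U$.

At a test point $O$ over $U$, write $g_n=f_nu$ with $|u|<1$. In the ring $E=H^0(B_U\otimes O)$ we get $f_n\in f_nuE$. Hence $f_n\in u^kE$ for all $k$, and so $f_n\in bE$ for every $b\neq0$. Since $|f_n|\to1$, the algebra $B_U$ is null at $O$. ∎

**Proof of Theorem C(2).** Each $V_v$ is perfect, so it is a field or a test ring. In the first case put $\kappa_v=V_v$. In the second put $\kappa_v=\mathfrak m_v\otimes_{V_v}V_v/bV_v$, for a nonzero nonunit $b$ depending only on the orbit of $v$. Define
$$\sigma(X)=\{[v]\in M(R)/\mathbb R_{>0}:X\otimes\kappa_v\neq0\}.$$

*(i) If $\sigma(X)=\emptyset$, then $X=0$.* The complex $X$ vanishes over every field. For $V_v$ of rank one, vanishing over the residue field gives $X\otimes V_v\simeq X\otimes\mathfrak m_v$. Then $X\otimes\kappa_v=0$ shows that $b$ acts invertibly on this complex. Vanishing over the fraction field now gives $X\otimes V_v=0$.

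The exact sequences $0\to W\to W_{\mathfrak p}\oplus W/\mathfrak p\to k(\mathfrak p)\to0$ give, by induction, $X\otimes W=0$ for valuation rings $W$ of finite rank. Every map from $R$ to a valuation ring factors through one of finite rank. So $X\otimes P=0$. Thus $\iota_P^{\otimes \nu(R)}\otimes X$ is a phantom isomorphism, and $X=0$.

*(ii) $\sigma(X\otimes Y)=\sigma(X)\cap\sigma(Y)$.* Only the inclusion $\supseteq$ at a point of rank one needs proof. Write $(V,\mathfrak m)$ for its valuation ring.

Nonzero cohomology modules $H$ of $X\otimes\kappa_v$ and $H'$ of $Y\otimes\kappa_v$ are killed by $b$, and satisfy $H=\mathfrak mH$ and $H'=\mathfrak mH'$. So they contain cyclic submodules $V/I$ and $V/I'$, with $I,I'$ nonzero and strictly contained in $\mathfrak m$. As $V$ has rank one,
$$\operatorname{Tor}_1^V(V/I,V/I')=(I\cap I')/II'\ne0.$$
Since $V$ has weak dimension one, $\operatorname{Tor}_1^V$ is left exact, so $\operatorname{Tor}^V_1(H,H')\ne0$. The Künneth sequence gives $(X\otimes\kappa_v)\otimes_V(Y\otimes\kappa_v)\ne0$. Hence $X\otimes Y\otimes\kappa_v\neq0$.

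*(iii) $\sigma(\kappa_v)=\{[v]\}$.* The complex $\kappa_v\otimes\kappa_v$ is nonzero, because its base change $\kappa_v\otimes_{V_v}\kappa_v$ is nonzero.

If $[v]\neq[w]$, some set $U=\{|g|<|f|\}$ contains exactly one of the two points, say $v$. Let $\Gamma\to R\to A$ have support $U$. Then $\Gamma\otimes\kappa_w=0$, and $A\otimes\kappa_v=0$ by Lemma 3.2. Therefore $\kappa_v\otimes\kappa_w=0$.

By (i) and (ii), $X\otimes Y=0$ exactly when $\sigma(X)\cap\sigma(Y)=\emptyset$. By (iii), every subset is $\sigma(X)$ for a coproduct $X$ of objects $\kappa_v$. The theorem follows. ∎

**Example 6.2 (a finiteness hypothesis is needed).** We adapt the binary tree ring of [HS]. Let $R$ be the perfection of
$$\mathbb F_p[x_s]/(x_s-x_{s0}x_{s1}),$$
where $s$ runs over the finite binary words. The ideal $I=(x_s)$ is idempotent, and so is $\sqrt I$.

These ideals differ. Indeed, at level $n$ the element $x_\emptyset^{1/p}$ is the monomial $\prod_{|s|=n}x_s^{1/p}$, which is not in the ideal generated by the $x_s$.

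The classes of complexes whose cohomology is killed by $I$, respectively by $\sqrt I$, therefore define distinct smashing subcategories [BH, Theorem B]. They have the same support.

## 7. Quotients and almost derived categories

**Proposition 7.1.** *Let $J\subseteq R$ be an ideal such that $S=R/J$ is a perfect $R$-complex. Let $\mathcal S_J\subseteq D(R)$ be the localizing subcategory generated by $S$. Then base change is an isomorphism*
$$\{\mathcal S\in\operatorname{Sm}(R):\mathcal S\subseteq\mathcal S_J\}\longrightarrow\operatorname{Sm}(S).$$
*If $\nu(R)<\infty$, then $\operatorname{Sm}(S)$ is therefore the lattice of almost open subsets of $\{v: J\subseteq c(v)\}$.*

*Proof.* The $\mathcal S_J$-local objects are those with $X\otimes S=0$. So $-\otimes S$ detects zero objects of $\mathcal S_J$. Apply this to $\Gamma\otimes A'$, whose vanishing means $\mathcal S\subseteq\mathcal S'$. It follows that base change reflects the order.

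Now let $\Gamma_S\to S\to A_S$ be a smashing triangle in $D(S)$, and put
$$\mathcal Y=\{X\in D(R):S\otimes X\text{ is local in }D(S)\}.$$
Since $S$ is a perfect complex, $\mathcal Y$ is closed under products. By (F) it defines a smashing subcategory, which is contained in $\mathcal S_J$. To identify its base change we must show, for $Y\in D(S)$, that
$$\Gamma_S\otimes_RY=0\iff\Gamma_S\otimes_SY=0.$$

The forward implication follows by base change along $S\otimes_RS\to S$. For the converse, the bimodule $S\otimes_RS$ has a finite Postnikov filtration whose layers are shifted modules over $H^0(S\otimes_RS)=S$. So $\Gamma_S\otimes_RY$ has a finite filtration with layers
$$\Gamma_S\otimes_S\operatorname{Tor}_i^R(S,S)\otimes_SY[i].$$
These vanish if $\Gamma_S\otimes_SY=0$. ∎

A polynomial ring over a Prüfer domain is coherent of finite weak dimension [G, §7.3]. So the proposition applies to every finitely presented algebra over a Prüfer domain.

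**Proof of Theorem D.** Let $\mathfrak m$ be the maximal ideal of $K^{\flat\circ}$. Since $R$ is perfect, $\widehat R\to\mathcal A^{\flat\circ}$ is an almost isomorphism. Also $\mathcal A^\circ/\varpi\cong\mathcal A^{\flat\circ}/t$ [S, §5]. So the almost derived category is equivalent to $\mathfrak m\otimes_{K^{\flat\circ}}D(R/t)$. Its smashing tensor ideals are the smashing subcategories of $D(R/t)$ contained in it.

The smashing subcategory $\mathfrak m\otimes_{K^{\flat\circ}}D(R)$ has support $\{|t|>0\}$. By Proposition 7.1 and Theorem C, the ideals in question correspond to the invariant open subsets of $\{0<|t|<1\}$.

Each orbit in this set meets the slice $\{|t|_v=|\varpi|\}$ exactly once, and the quotient is homeomorphic to the slice. The slice is the Berkovich spectrum of $\widehat R[1/t]=\mathcal A^\flat$. Tilting identifies it with that of $\mathcal A$ [KL, Theorem 3.3.7]. ∎

**Proof of Theorem E.** By Proposition 7.1 we may take $S=R=V[T_1,\dots,T_n]$. Let $k=V/\mathfrak m$. Fix $0\ne t\in\mathfrak m$, dividing $p$ in the case of mixed characteristic.

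The map $V/t\to k$ has a ring section. In equal characteristic, take a maximal subfield of $V$. In mixed characteristic, do the same in the tilt of the completion. The same argument applies to algebraically closed valued extensions. We fix a section, so that $R/t=k[T]\otimes_kV/t$.

Let $U$ be the support of a smashing triangle $\Gamma\to R\to A$. The loci $\{|t|=1\}$ and $\{|t|=0\}$ are the spaces $M(-)$ of the two fibres of $R$, which are noetherian. By Neeman's theorem, $U$ meets them in the preimages under $c$ of specialization closed subsets $Z_\eta$ and $Z'$ of the generic and special fibres.

Call $v$ *mixed* if $0<|t|_v<1$. Let $Z_0$ be the set of centres of the mixed points of $U$.

*Step 1: if $v,w$ are mixed points with the same centre $\mathfrak q$, and $v\in U$, then $w\in U$.* The image of $\mathfrak q$ in $k[T]$ is finitely generated. So for $e\in\mathfrak m$ of absolute value close enough to $1$, both maps $R\to V_v/e$ and $R\to V_w/e$ factor through
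$$C=k(\mathfrak q)\otimes_kV/e.$$

Every element of $C$ is a unit times an element of $V$. To see this, expand it in a $k$-basis of $k(\mathfrak q)$ and factor out a largest coefficient. So the finitely generated ideals of $C$ are extended from $V/e$. Both $C$ and $V_w/e$ are flat over $V/e$. It follows that the local map $C\to V_w/e$ is faithfully flat.

Apply the definition of almost openness at $v$, with $b=e$ and $a\notin eO$. We obtain a system that is solvable outside $U$ but not in $C$. It is therefore unsolvable in $V_w/e$, and $w\in U$.

*Step 2: $Z_0$ is specialization closed.* Let $\mathfrak q\subseteq\mathfrak q'$ be primes of the special fibre. Choose a $k$-algebra map $\psi\colon k[T]\to\kappa[[s]]$, with $\kappa$ algebraically closed, such that $\psi^{-1}(0)$ and $\psi^{-1}((s))$ correspond to $\mathfrak q$ and $\mathfrak q'$.

Choose an algebraically closed real-valued extension of the fraction field of $V$, with valuation ring $V'$ and residue field $\kappa$. Choose a section $\kappa\to V'/t$. Apply it to the series $\psi(T_i)$ and lift the results. This gives a $V$-algebra map $\varphi\colon R\to V'[[s]]$.

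For $0<r\le1$ define
$$|f|_{v_r}=\sup_i|a_i|r^i,\qquad\text{where }\varphi(f)=\sum a_is^i.$$
For $r<1$ this is a mixed point with centre $\mathfrak q'$, and $v_r\to v_1$ as $r\to1$.

The centre of $v_1$ is $\mathfrak q$. Indeed, if $f\notin\mathfrak q$, then some $a_i$ is a unit. If $f\in\mathfrak q$, the finitely many coefficients of $f$ agree with the section applied to their residues, modulo a single nonunit of $V'$ dividing $t$. That nonunit then divides every $a_i$.

If $\mathfrak q\in Z_0$, then $v_1\in U$ by Step 1. Since $U$ is open, $\mathfrak q'\in Z_0$.

The construction also shows that every prime of the special fibre is the centre of a mixed point. Hence $Z'\subseteq Z_0$, because $\Gamma\otimes k(c(v))\ne0$ implies $\Gamma\otimes V_v\ne0$.

*Step 3: $Z=Z_\eta\cup Z_0$ is specialization closed.* Let $\mathfrak p\in Z_\eta$, and let $\mathfrak q\supset\mathfrak p$ lie in the special fibre. Choose a valuation ring $W$ dominating $(R/\mathfrak p)_{\mathfrak q}$. Localize it at $\sqrt{tW}$ and divide by $\bigcap_j t^jW$. This gives a mixed point $w$ whose kernel contains $\mathfrak p$ and whose centre is contained in $\mathfrak q$. The kernel lies in $Z_\eta$, so $\Gamma\otimes V_w\ne0$. Thus $c(w)\in Z_0$, and $\mathfrak q\in Z_0$ by Step 2.

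We have shown that
$$U=c^{-1}(Z')\cup\bigl(\{|t|>0\}\cap c^{-1}(Z)\bigr),$$
and $U$ determines the pair $(Z',Z)$. Conversely, $\operatorname{Spec}R$ is a noetherian space, so its specialization closed subsets are Thomason. For any pair $(Z',Z)$, the subcategory described in the theorem is therefore smashing, and it has the displayed support. Theorem A completes the proof. ∎
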